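\documentclass{amsart}
\usepackage{amssymb}

\def\Q{{\mathbf Q}}
\def\Z{{\mathbf Z}}
\def\C{{\mathbf C}}
\def\F{{\mathbf F}}
\def\PP{{\mathbf P}}
\def\Qb{\overline{\Q}}
\def\O{{\mathcal O}}
\def\NN{{\mathcal N}}
\def\Y{{\mathcal Y}}
\def\et{{\text{\'et}}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\spn}{sp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\cl}{cl}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title[Semistability and independence of $\ell$]
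{Semistability of \'etale cohomology and independence of $\ell$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove two unconditional results on the Serre--Tate problem of
independence of $\ell$ over $p$-adic fields. For every smooth projective
threefold, the set of irreducible representations of the Weil group
occurring in $H^3$ is the same for all $\ell$ in a set of density one, and
its members occur for every $\ell\ne p$. For a variety of any dimension
with finite Albanese morphism, the reductive monodromy group of the Weil
group is the same for all $\ell$, including $p$. In both cases we obtain
criteria for semistability in terms of cohomology with finite coefficients.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective geometrically connected variety over a
finite extension $K$ of $\Q_p$. Write $\bar X=X\times_K\bar K$, and let
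$I\subset W\subset\Gal(\bar K/K)$ be the inertia group and the Weil group.
For $\ell\ne p$, an open subgroup of $I$ acts unipotently on
$H^k_\et(\bar X,\Q_\ell)$, and this representation is called
\emph{semistable} if all of $I$ does. For $\ell=p$ the term has Fontaine's
meaning. Serre and Tate asked whether the traces of elements of $W$ on
$H^k_\et(\bar X,\Q_\ell)$ are rational and independent of $\ell$ (see the
Appendix to \cite{ST}, and \cite{Fo} for $\ell=p$). In general it is not
even known whether semistability depends on $\ell$.

For abelian varieties the answer to their question is yes, and $H^1$ is
semistable exactly when $X$ has semistable reduction
\cite[IX]{SGA7}. Silverberg and Zarhin \cite{SZ} showed how to test this on
$H^k_\et(\bar X,\Z/n\Z)$, and suggested that one should go on to general
motives. The difficulty is that a test with coefficients in $\Z/n\Z$ speaks
only about the primes dividing $n$. Without a N\'eron model, something else
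must carry the conclusion to other primes.

Ochiai \cite{Oc} proved that the alternating sum of the traces is
independent of $\ell$. Saito \cite{Sa} extended this to algebraic
correspondences. His theorem settles the problem for surfaces, and whenever
the K\"unneth components of the diagonal are algebraic. Umezaki \cite{Um}
bounded the index in $I$ of the subgroup acting unipotently, uniformly in
$\ell$, in terms of Betti and Chern numbers. For local fields of equal
characteristic much more is known; see \cite{CL}. For a threefold over $K$,
however, the alternating sum controls only $H^3-H^2-H^2(-1)$. A ramified
constituent could cancel there, and so be present for one prime and absent
for another. Our first theorem excludes this outside a set of primes of
density zero.

\begin{thm}
\label{threefold}
Suppose $\dim X=3$. If an irreducible representation of $W$ does not occur
in $H^3_\et(\bar X,\Qb_\ell)$ for one prime $\ell\ne p$ and one isomorphism
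$\Qb_\ell\cong\C$, then there is a set of primes $\ell$ of density one for
which it does not occur under any such isomorphism. The same holds with
$H^*$ in place of $H^3$.
\end{thm}

Thus if $H^3$ is semistable, or tame, for one $\ell\ne p$, then it is so for
a set of primes of density one. For $\ell$ in a set of density one, the
index in $I$ of the subgroup acting unipotently on $H^3$ is bounded in
terms of the third Betti number alone. When $H^3$ has no repeated
constituent for a positive proportion of the primes, we get the full
Serre--Tate assertion for all $\ell\ne p$ (Corollary \ref{threecor}).

The second theorem has no exceptional primes and no restriction on the
dimension. Let $G_\ell(X)$ be the Zariski closure of the image of $W$ in the
Frobenius semisimple Weil--Deligne representation attached to
$H^*_\et(\bar X,\Q_\ell)$, viewed as a group over $\C$.

\begin{thm}
\label{albanese}
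Suppose the Albanese morphism of $\bar X$ is finite. Then the group
$G_\ell(X)$, together with the homomorphism $W\to G_\ell(X)$, is independent
of the prime $\ell$, including $\ell=p$, and of the isomorphism
$\Qb_\ell\cong\C$.
\end{thm}

In particular the semistability of $H^*$, its tameness, and the finite
quotient of $I$ that acts on it are independent of $\ell$. Every smooth
projective variety has a finite cover with finite Albanese morphism, so the
motives involved are arbitrary.

We do not solve the Serre--Tate problem in general. The theorems do not
determine multiplicities or the monodromy operator, and we are unable to
remove the exceptional primes from Theorem \ref{threefold}.

Notation is fixed in \S\ref{notation}, and \S\ref{linalg} contains some
algebra. In \S\ref{finite} we study the $\ell$-adic numbers built from
cycles over $\bar\F_p$ and the inverse of the Lefschetz operator, which is
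not known to be algebraic. We show that such a number vanishes either for
all $\ell$ or only on a set of density zero. The method is to make it appear
in the discriminant of the vanishing cohomology of a hypersurface, and to
show that this discriminant is rational modulo squares. Frobenius
polynomials are related to discriminants in \cite{EJ}, and Clozel \cite{Cl}
studied cycles by choosing $\ell$ through a splitting condition. Theorem
\ref{threefold} is proved in \S\ref{three}. Theorem \ref{albanese} is proved
in \S\ref{alb}, with generic vanishing and the complex used by Green,
Lazarsfeld and Popa \cite{GL,LP}. The criteria with finite coefficients are
in \S\ref{modn}.

\section{Notation and definitions}
\label{notation}

Density means natural density. We view $\Qb$ as a subfield of $\C$, and we
fix an embedding $\bar K\subset\C$. A \emph{realization} is a pair
$\lambda=(\ell,\iota)$, where $\ell$ is a prime and
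$\iota:\Qb_\ell\to\C$ is an isomorphism. We say that $\lambda$ lies above
$\ell$.

For a projective variety $Y$ over $K$, take the Weil--Deligne representation
attached to $H^k_\et(\bar Y,\Q_\ell)$, pass to its Frobenius
semisimplification, forget the monodromy operator, and apply $\iota$. Call
the resulting semisimple representation of $W$ $H^k_\lambda(Y)$. This
construction is compatible with pullbacks and cup products. The group $I$
acts through a finite quotient, and acts trivially exactly when
$H^k_\et(\bar Y,\Q_\ell)$ is semistable. For $\ell\ne p$, the
representations $H^k_\lambda(Y)$ and
$H^k_\et(\bar Y,\Q_\ell)\otimes_\iota\C$ have the same constituents.

\begin{thm}
\label{known}
The following are independent of $\lambda$:
\begin{enumerate}
\item[(i)] the virtual representation
$\chi_\lambda(Y)=\sum(-1)^k[H^k_\lambda(Y)]$, for every projective $Y$;
\item[(ii)] the isomorphism class of $H^1_\lambda(X)$.
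\end{enumerate}
\end{thm}

\begin{proof}
For smooth $Y$, (i) is Theorems B and D of \cite{Oc}. The general case
follows by resolution of singularities and additivity. Part (ii) is the
case of an abelian variety; see \cite[IX, 4.3]{SGA7}, \cite{CI} and
\cite{No}.
\end{proof}

\begin{defn}[\cite{SZ}]
For $r\ge1$, let $N(r)$ be the set of prime powers $\ell^m$ with
$0\le m(\ell-1)\le r$.
\end{defn}

\section{Some algebra}
\label{linalg}

For a nondegenerate symmetric bilinear space $V$ over a field of
characteristic zero, $\disc V$ is the determinant of a Gram matrix, modulo
squares. The spinor norm $\spn$ takes the reflection in $\delta$ to the
square class of $(\delta,\delta)$. Thus $\spn(-1)=\disc V$.

\begin{lem}
\label{spinor}
Suppose $\dim V=m$.
\begin{enumerate}
\item[(i)] If $s_1,\dots,s_m$ are the reflections in the members of a basis
of $V$, then $1$ is not an eigenvalue of $s_1\cdots s_m$.
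\item[(ii)] If $g$ is an isometry and $\det(1-g)\ne0$, then $\det g=(-1)^m$
and $\disc V=\spn(g)\det((1-g)/2)$ modulo squares.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\delta_1,\dots,\delta_m$ be the basis. If $s_1\cdots s_mx=x$, then
$s_2\cdots s_mx-x=s_1x-x$. The left side is in the span of
$\delta_2,\dots,\delta_m$ and the right side is a multiple of $\delta_1$, so
both vanish. Continuing, we find that $x$ is orthogonal to every $\delta_i$.
This gives (i). By Zassenhaus \cite{Za}, an isometry $u$ without the
eigenvalue $-1$ has determinant $1$ and spinor norm $\det((1+u)/2)$. Take
$u=-g$ to get (ii).
\end{proof}

\begin{lem}
\label{perturb}
Suppose $\Delta$ is an endomorphism of a finite-dimensional complex vector
space $P$, and $U\subset P$ is a subspace with $\im\Delta+U=P$. Suppose
$\pi:P\to P_0$ is linear, and injective on $\ker\Delta$. Then
$\det(\Delta+C\pi)$ is a nonzero polynomial in $C\in\Hom(P_0,U)$.
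\end{lem}

\begin{proof}
Choose $C$ so that $C\pi$ induces an isomorphism
$\ker\Delta\to\coker\Delta$. Then the coefficient of $t^{\dim\ker\Delta}$ in
$\det(\Delta+tC\pi)$ is nonzero.
\end{proof}

\begin{lem}
\label{acyclic}
Suppose $R$ is a regular local ring of dimension $c$ with residue field
$\kappa$. Suppose $C$ is a bounded complex of finite free $R$-modules whose
cohomology is nonzero and of finite length. Then $H^i(C\otimes\kappa)\ne0$
for $c+1$ consecutive values of $i$.
\end{lem}

\begin{proof}
We may assume $C$ is minimal, so that $H^i(C\otimes\kappa)=C^i\otimes\kappa$.
A maximal string of consecutive nonzero terms is a direct summand of $C$. If
it had at most $c$ terms, the acyclicity lemma \cite[I.1.8]{PS} would make
it a resolution of a nonzero module of finite length. But such a module has
projective dimension $c$.
\end{proof}

\section{Lemmas over finite fields}
\label{finite}

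In this section varieties are smooth and projective over $\bar\F_p$, cycles
have rational coefficients, cohomology has coefficients in $\Q_\ell$, and
$\ell$ runs through the primes different from $p$. We use the weak and hard
Lefschetz theorems \cite[4.1]{W2}. A family $x_\ell\in\Q_\ell^*$ is
\emph{rational modulo squares} if there is an $x\in\Q^*$ such that
$x_\ell\in x\Q_\ell^{*2}$ for every $\ell$.

Suppose $T$ is connected of dimension $2r+1\ge3$ and $Y\subset T$ is a
smooth ample divisor. Let $V(Y)$ be the orthogonal complement of
$H^{2r}(T)(r)$ in $H^{2r}(Y)(r)$. The cup product is nondegenerate on
$V(Y)$.

\begin{lem}
\label{vanishing}
Suppose $\O(Y)$ is very ample. Suppose that on a dense open subset of $T$
its sections generate the $2$-jets at each point, and the $1$-jets at each
pair of points. Then $\disc V(Y)$ is rational modulo squares.
\end{lem}

\begin{proof}
Consider the members of $|Y|$ that are singular outside the open subset, or
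have a singularity that is not an ordinary double point, or have two
singular points. They form a set of codimension at least $2$. So a general
pencil is a Lefschetz pencil \cite[XVII]{SGA7}. Choose one, defined over a
finite field $\F_q$. The spaces $V(Y_t)$ of its smooth members form an
orthogonal local system on an open set $U\subset\PP^1$, with fiber isometric
to $V=V(Y)$.

The geometric monodromy group is topologically generated by the conjugates
of the local monodromy groups. By the Picard--Lefschetz formula, which holds
also for $p=2$ \cite[XV, 3.4]{SGA7}, each of these is trivial or is
generated by the reflection in a vector of norm $\epsilon=2(-1)^r$. By the
global invariant cycle theorem \cite[6.2.12]{W2} and weak Lefschetz, $V$ has
no nonzero invariant vector. So the vectors of these reflections span $V$.
By Lemma \ref{spinor}(i), some element of the geometric monodromy group does
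not have the eigenvalue $1$.

Apply Chebotarev's theorem over $\F_{q^2}$, for a single $\ell$. We get a
point $t\in U(\F_{q^{2e}})$ whose Frobenius $F$ has $\det(1-F\mid V)\ne0$.
This determinant is a rational number independent of $\ell$, by \cite{W1}
applied to $Y_t$ and $T$.

Now let $\ell$ be arbitrary. For an isometry $g$ with $\det g=(-1)^j$, put
$\psi(g)=\spn(g)\epsilon^j$. Then $\psi$ is a continuous homomorphism to a
group of exponent $2$, trivial on the geometric monodromy group. Since $F$
has even degree, $\psi(F)=1$. By Lemma \ref{spinor}(ii),
\[
\disc V=\epsilon^{\dim V}\det((1-F)/2)\quad\text{modulo squares.}\qedhere
\]
\end{proof}

Suppose $Z$ is connected of dimension $n$, with an ample class $h$. If $z$
is an $r$-cycle and $2r\le n$, let $z^\sharp\in H^{2r}(Z)(r)$ be the class
with $h^{n-2r}z^\sharp=\cl(z)$. Define a symmetric pairing on $r$-cycles by
\[
[z,z']=\Bigl(\int_Z z^\sharp\cl(z')\Bigr)_\ell\in\prod_{\ell\ne p}\Q_\ell .
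\]

\begin{lem}
\label{gram}
Suppose $0<2r<n$, and $Z_1,\dots,Z_s\subset Z$ are disjoint smooth connected
subvarieties of dimension $r$. For $d\ge1$ let $c_a(d)\in\Z$ be the degree of
$c_r(N_{Z_a/Z}-\O(dh)^{n-2r})$. Then for all large $d$ the determinant
\[
\det\bigl([Z_a,Z_b]-d^{n-2r}c_a(d)\delta_{ab}\bigr)_{a,b}
\]
is nonzero for every $\ell$ and is rational modulo squares.
\end{lem}

\begin{proof}
By the Bertini theorem of \cite{AK} there are smooth complete intersections
$Y\subset T\subset Z$ of members of $|dh|$, of dimensions $2r$ and $2r+1$,
that contain every $Z_a$. Blow up $\bigcup Z_a$ to get
$\tilde Y\subset\tilde T$, and let $E=\sum E_a$ be the exceptional divisor
of $\tilde T$. Then $\tilde Y$ is a smooth member of $|dh-E|$. For large
$d$, Lemma \ref{vanishing} applies to both $Y\subset T$ and
$\tilde Y\subset\tilde T$.

The blow-up formula gives an orthogonal decomposition
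$H^{2r}(\tilde Y)=H^{2r}(Y)\oplus J$, where
$J\cong\bigoplus_a\bigoplus_{i=1}^{r-1}H^{2r-2i}(Z_a)(-i)$. The group
$H^{2r}(\tilde T)$ is the direct sum of $H^{2r}(T)$, a space mapping
isomorphically to $J$, and the lines spanned by the $E_a^r$. Modulo $J$, the
class $E_a^r$ restricts to $\pm\gamma_a$, where $\gamma_a$ is the class of
$Z_a$ in $Y$. Let $\gamma_a'$ be the projection of $\gamma_a$ to $V(Y)$.
Since $H^{2r}(\tilde T)$ injects into $H^{2r}(\tilde Y)$ with nondegenerate
image, the $\gamma_a'$ are a basis of a nondegenerate subspace of $V(Y)$
with orthogonal complement $V(\tilde Y)$. So their Gram determinant is
rational modulo squares.

Put $D=d^{n-2r}$. The projection of $\gamma_a$ to
$H^{2r}(T)(r)=H^{2r}(Z)(r)$ is $Z_a^\sharp/D$. Hence
$(\gamma_a',\gamma_b')=c_a(d)\delta_{ab}-[Z_a,Z_b]/D$.
\end{proof}

\begin{lem}[Kleiman]
\label{smoothing}
Suppose $0<2r<n$, $\xi$ is an $r$-cycle on $Z$, and $Z'\subset Z$ is a closed
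subset of dimension at most $r$. Then there is a smooth connected
subvariety, disjoint from $Z'$, that is algebraically equivalent to
$a\xi+bh^{n-r}$ for some $a\in\Q^*$ and $b\in\Q$.
\end{lem}

\begin{proof}
Apart from connectedness this is what the proof of Theorem 5.8 of \cite{Kl}
gives. The subvariety is the degeneracy locus of general sections of a
twist of a globally generated bundle, and so it misses $Z'$. These loci form
a family with irreducible total space. The components of a general member
are therefore algebraically equivalent, and we may take one of them.
\end{proof}

\begin{defn}
Call an $r$-cycle $z$ with $2r\le n$ \emph{primitive} if $h\cl(z)=0$ for
every $\ell$. Let $\NN\subset\prod_{\ell\ne p}\Q_\ell$ be the set of all
$[z,z']$, where $z$ and $z'$ are primitive cycles of the same dimension on
some $(Z,h)$.
\end{defn}

Products are given the sum of the ample classes. If $z_1$ and $z_2$ are
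primitive, the binomial theorem shows that $z_1\times z_2$ is primitive and
\begin{equation}
\label{product}
(z_1\times z_2)^\sharp=c\,z_1^\sharp\otimes z_2^\sharp,
\end{equation}
where $c\in\Q^*$ depends only on the dimensions. A point is primitive. So is
the difference $w$ of the two rulings of $\PP^1\times\PP^1$, and
$[w,w]=-2$.

\begin{lem}
\label{ring}
The set $\NN$ is a $\Q$-algebra. Suppose $M$ has pure dimension $3$ and an
ample class $h$, and let $\Lambda:H^4(M)(2)\to H^2(M)(1)$ be the inverse of
$h$. If $u_1,\dots,u_s:H^2(M)(1)\to H^4(M)(2)$ are induced by cycles on
$M\times M$, then $\Tr(\Lambda u_1\cdots\Lambda u_s)\in\NN$.
\end{lem}

\begin{proof}
By \eqref{product}, $\NN$ is closed under products, and it contains $\Q$. To
add $[z_1,z_1']$ and $[z_2,z_2']$, first multiply by copies of $w$ until all
four cycles have the same positive dimension. The cycles
$z_1\times\mathrm{pt}$ and $z_1'\times\mathrm{pt}$ are then orthogonal to
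$\mathrm{pt}\times z_2$ and $\mathrm{pt}\times z_2'$, and suitable rational
combinations of them give the sum.

View $\Lambda$ as a class in $H^2(M)\otimes H^2(M)(2)$. The trace is the
pairing of $\Lambda^{\otimes s}$ with a cycle on $M^{2s}$. We have
$\Lambda=\sum_i\bigl(h_i\otimes h_i/(h_i^3)+\Lambda_i\bigr)$, where $h_i$ is
the restriction of $h$ to the component $M_i$, and $\Lambda_i$ is the tensor
dual to the form $\int xyh_i$ on the primitive part of $H^2(M_i)(1)$. So the
trace is a rational combination of $1$ and of pairings of classes
$\Lambda_{i_1}\otimes\dots\otimes\Lambda_{i_t}$ with cycles $\xi$.

By \cite{KM}, the projector $\pi_i$ of $H^*(M_i)$ onto
$\ker(h:H^4\to H^6)$, along $h_i^2$ and the other degrees, is given by a
cycle independent of $\ell$. Applying these projectors to all factors makes
$\xi$ primitive and does not change the pairing. Let $q_i$ be obtained by
applying $\pi_i\otimes\pi_i$ to the image of $h_i$ under the diagonal. Then
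$q_i$ is a primitive $2$-cycle on $M_i\times M_i$, and
$q_i^\sharp=\Lambda_i/2$. By \eqref{product} the pairing is a rational
multiple of $[q_{i_1}\times\dots\times q_{i_t},\xi]$.
\end{proof}

\begin{thm}
\label{density}
If $\theta\in\NN$ is nonzero, then the set of $\ell$ with $\theta_\ell=0$
has density zero.
\end{thm}

\begin{proof}
Let $S=\{\ell:\theta_\ell\ne0\}$, and let $S_0\subset S$ be finite. For
$\ell\in S_0$ choose $t_\ell\in\Q_\ell^*$ with $t_\ell\ne1$. We claim that
there is an $x\in\Q^*$ with
\begin{equation}
\label{claim}
x\in t_\ell\Q_\ell^{*2}\ \text{ for }\ell\in S_0,\qquad
x\in\Q_\ell^{*2}\ \text{ for }\ell\notin S .
\end{equation}
Grant this. Taking one prime in $S_0$ and a nonsquare $t_\ell$, we see that
$S$ contains the inert primes of a quadratic field, so $S$ is infinite.
Taking $s$ primes in $S_0$, we then get $s$ numbers $x$ that are independent
modulo squares. The primes outside $S$ split completely in a field of degree
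$2^s$. As $s$ is arbitrary, the theorem follows.

Write $\theta=[z,z']$ with primitive $(r-1)$-cycles on $Z_0$. Put
\[
Z=Z_0\times(\PP^1\times\PP^1)\times(\PP^1\times\PP^1)^{5r},\qquad n=\dim Z,
\]
and let $j$ be the involution exchanging the two lines in the middle factor.
It preserves $h$. The cycles $\xi_0=z\times w\times\mathrm{pt}$ and
$\xi_0'=z'\times w\times\mathrm{pt}$ are primitive, and $j$ changes their
signs. After rescaling, $[\xi_0,\xi_0']=\theta$.

Divide the last $5r$ surfaces into five blocks of $r$. For each block take
the product of $w$ on its surfaces and of points on all other factors. These
five cycles are primitive, fixed by $j$, and mutually orthogonal, with
nonzero rational norms. Let $R$ be their $\Q$-span. It is orthogonal to
$\xi_0$ and $\xi_0'$. For $v,v'\in R$ put $\xi=\xi_0+v$ and
$\xi'=\xi_0'+v'$. The Gram determinants of $(\xi,\xi')$ and $(\xi,j\xi')$
are
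\[
f_\pm=\bigl([\xi_0,\xi_0]+[v,v]\bigr)\bigl([\xi_0',\xi_0']+[v',v']\bigr)
-\bigl([v,v']\pm\theta\bigr)^2 .
\]
Let $\ell\in S_0$. If $[v,v']=\theta_\ell$ and the first two factors equal
$4\theta_\ell^2/(1-t_\ell)$ and $1$, then $f_+/f_-=t_\ell$. A
five-dimensional quadratic space over $\Q_\ell$ represents every
nondegenerate binary form. So by weak approximation we can choose
$v,v'\in R$ with $f_\pm\ne0$ and $f_+/f_-\in t_\ell\Q_\ell^{*2}$ at each
$\ell\in S_0$.

Let $Z_3$ be a smooth complete intersection of dimension $r$, with class a
multiple of $h^{n-r}$. Use Lemma \ref{smoothing} to choose $Z_1$ for $\xi$,
disjoint from $Z_3$, and then $Z_2$ for $\xi'$, disjoint from $Z_1$, $Z_3$,
$jZ_1$ and $jZ_3$. The cycles $\xi$, $\xi'$ and $j\xi'$ are orthogonal to
$h^{n-r}$. Hence the triples $(Z_1,Z_2,Z_3)$ and $(Z_1,jZ_2,Z_3)$ have Gram
determinants $cf_+$ and $cf_-$, with the same $c\in\Q^*$.

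Apply Lemma \ref{gram} to both triples with the same $d$, and call the
determinants $g_+$ and $g_-$. Choose $x\in\Q^*$ representing $g_+/g_-$ modulo
squares. If $d$ is divisible by high powers of the primes in $S_0$, then at
those primes $g_\pm$ is close to $cf_\pm$, and so
$x\in t_\ell\Q_\ell^{*2}$. If $\theta_\ell=0$, the two Gram matrices agree at
$\ell$. The integers $c_a(d)$ agree as well, because $j$ preserves $h$. Thus
$g_+=g_-$ at $\ell$. This proves \eqref{claim}.
\end{proof}

A realization $\lambda=(\ell,\iota)$ defines a homomorphism
$\NN\otimes\Qb\to\C$, sending $\theta\otimes a$ to $\iota(\theta_\ell)a$.
Write it as $\theta\mapsto\theta_\lambda$.

\begin{cor}
\label{densitycor}
Suppose $\theta\in\NN\otimes\Qb$ is nonzero. Then $\theta_\lambda\ne0$ for
all $\lambda$ above a set of primes of density one.
\end{cor}

\begin{proof}
By Theorem \ref{density}, $\NN$ is a domain. An irreducible polynomial over
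$\Q$ with a root in its fraction field has a root in $\Q_\ell$ for a set of
$\ell$ of density one, and so is linear by Chebotarev's theorem. Therefore
$\NN\otimes E$ is a domain for every number field $E$. If
$\theta\in\NN\otimes E$, its norm is a nonzero element of $\NN$. Apply
Theorem \ref{density} to the norm.
\end{proof}

\section{Threefolds}
\label{three}

In this section $\dim X=3$, realizations lie above primes $\ell\ne p$, and
$H^k$ denotes geometric $\ell$-adic cohomology tensored with $\C$ through
$\iota$. We write $\gr_j$ for the part of Frobenius weight $j$, and $N$ for
the monodromy operator. A virtual representation of $W$ is \emph{constant}
if it does not depend on $\lambda$.

\begin{lem}
\label{alteration}
There are a finite Galois extension $L/K$, a finite group $G$ surjecting
onto $\Gal(L/K)$ with kernel $G_0$, a projective strictly semistable scheme
$\Y$ over $\O_L$ with a compatible action of $G$, and a $G$-equivariant
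morphism $f:Y=\Y_L\to X_L$ that is generically a $G_0$-torsor. The field $L$
can be enlarged to contain any given finite extension, without changing
$\bar Y$.
\end{lem}

\begin{proof}
Theorem 5.9 of \cite{dJ} gives such data with $\Y$ an iterated fibration in
pointed nodal curves, and hence log smooth over $\O_L$. After extending $L$,
a projective subdivision of its cone complex makes $\Y$ strictly semistable
\cite{KKMS}. The subdivision can be chosen equivariantly: subdivide the
quotient by $G$ of the barycentric subdivision, or use the functorial
construction of \cite{ALT}. If $\Y$ is already semistable, this step does
not alter the generic fiber.
\end{proof}

Let $Y^\circ\subset Y$ be a dense affine open set on which $f$ is a torsor
over its image. We have
\[
H^k(Y)^{G_0}=H^k(X)\oplus J^k,\qquad J^k=H^k(Y)^{G_0}\cap\ker f_* ,
\]
and $J^k$ restricts to zero on $Y^\circ$. Let $E$ be a smooth projective
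alteration of the divisor $Y-Y^\circ$. Enlarging $L$, we may assume that $E$
has a projective strictly semistable model. By \cite[8.2.8]{H3},
\begin{equation}
\label{gysin}
J^k\subset\im\bigl(H^{k-2}(E)(-1)\to H^k(Y)\bigr).
\end{equation}
Thus $J^0=J^1=0$. Moreover $J^2(1)=(\NS(\bar Y)_\Q^{G_0}\cap\ker f_*)\otimes\C$
is constant.

Let $D^{(i)}$ be the disjoint union of the $(i+1)$-fold intersections of
components of the geometric special fiber of $\Y$. The weight spectral
sequence \cite{RZ,Sa} is
\[
E_1^{a,b}=\bigoplus_{i\ge\max(0,-a)}H^{b-2i}(D^{(a+2i)})(-i)
\ \Longrightarrow\ H^{a+b}(Y).
\]
Its first differential is a signed sum of restriction and Gysin maps,
$E_2^{a,b}=\gr_bH^{a+b}(Y)$, and $N$ is induced by the identity maps of the
summands. The group $\tilde W=W\times_{\Gal(L/K)}G$ acts on it, and
$\tilde W/G_0=W$. On each $H^*(D^{(i)})$ the action is by algebraic
correspondences independent of $\lambda$, made from automorphisms, signs and
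powers of Frobenius.

Put $M=D^{(0)}$ and $S=D^{(1)}$, and let
\[
\rho:A=H^2(M)(1)\to P=H^2(S)(1)
\]
be the signed restriction map. Fix a $G$-invariant ample class $h$ on $\Y$.
Give $A$ the form $\int_Mxyh$, and $P$ the cup product. Both forms are
nondegenerate and $\tilde W$-invariant. By the Hodge index theorem they
remain nondegenerate on the subspaces $A_0$ and $P_0$ spanned by divisor
classes. Let $\rho^\dagger=\Lambda\rho^t$ be the adjoint of $\rho$, and put
$\Delta=\rho\rho^\dagger$.

\begin{lem}
\label{radical}
There is an exact sequence
\[
0\to R\otimes\C\to\ker\rho\to\gr_2H^2(Y)(1)\xrightarrow{N}\gr_0H^2(Y)\to0,
\]
with $R\subset\NS(M)_\Q$ independent of $\lambda$. Furthermore
$\im\rho=\im\Delta+\rho(A_0)$.
\end{lem}

\begin{proof}
We have $E_1^{0,2}(1)=A\oplus H^0(D^{(2)})$. The map on $\ker\rho$ sends $x$
to the class of $(x,0)$. If $N$ kills the class of a cocycle $(x,u)$, then
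$u$ is the image of an element of $H^0(S)=E_1^{-1,2}(1)$, and subtracting a
coboundary makes $u=0$. The kernel of our map is spanned by the Gysin image
of $\ker(H^0(S)\to H^0(D^{(2)}))$. This defines $R$. The weight-monodromy
conjecture holds for $H^2(Y)$, by \cite{RZ} and the Lefschetz theorems. So
$N$ is onto, and $\gr_2H^2(Y)$ is the direct sum of $\ker N$ and
$N\gr_4H^2(Y)$.

This sum is orthogonal for the form $\int_Yxyh$. By hard Lefschetz on
$\bar Y$, that form is therefore nondegenerate on $\ker N$. Now $\ker\rho$
is the weight $2$ part of $H^2$ of the special fiber, twisted by $1$, and
our map is the specialization map. It thus preserves the forms. Hence the
radical of $\ker\rho$ is $R\otimes\C$, which lies in $A_0$. Since $A_0$ is
nondegenerate,
\[
A=R^\perp+A_0=\ker\rho+\im\rho^\dagger+A_0 .
\]
Now apply $\rho$.
\end{proof}

\begin{lem}
\label{constant}
The class of $\gr_jH^k(X)$ is constant, except possibly when $(k,j)$ is
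$(2,2)$, $(3,2)$, $(3,4)$ or $(4,4)$. Any two of the classes
\[
[\gr_2H^3(X)(1)],\qquad[\gr_2H^2(X)(1)],\qquad[(\coker\rho)^{G_0}]
\]
have constant difference.
\end{lem}

\begin{proof}
The row $b=0$ of the spectral sequence comes from a complex of $\Q$-vector
spaces, and the row $b=1$ from a complex of Picard varieties. So $\gr_0$ and
$\gr_1$ of $H^k(Y)^{G_0}$ are constant. By \eqref{gysin} the same is true of
$H^k(X)$ for $k\le2$. Hard Lefschetz gives
\begin{equation}
\label{duality}
H^k(X)^\vee\cong H^k(X)(k),\qquad H^{6-k}(X)\cong H^k(X)(k-3).
\end{equation}
This settles all degrees $k\ne3$. Taking the part of each weight in Theorem
\ref{known}(i), we get the assertion for $k=3$ and the constancy of the
first difference. Lemma \ref{radical} compares the second class with
$[(\ker\rho)^{G_0}]$. Finally, $[A^{G_0}]$ and $[P^{G_0}]$ are constant by
\cite{KM}.
\end{proof}

The action of $\tilde W$ on $A\oplus P$ factors through a group in which a
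power of Frobenius generates a central subgroup of finite index. Divide its
group algebra over $\Qb$ by the characteristic polynomial of that element.
The quotient is a product of matrix algebras over local rings, and does not
depend on $\lambda$. So for each irreducible representation $\tau$ of $W$
there is one element $e_\tau\in\Qb[\tilde W]$ that acts, for every
$\lambda$, as the projector onto the largest subspace all of whose
constituents are $\tau$. Put $P_\tau=e_\tau P$.

\begin{lem}
\label{cokernel}
Suppose $\tau$ has weight $0$, and $\tau(-1)$ does not occur in
$H^3_\lambda(X)$. Then in the realization $\lambda$, both $P_\tau$ and
$P_{\tau^\vee}$ lie in $\im\Delta+P_0$.
\end{lem}

\begin{proof}
We have $E_1^{1,2}(1)=P\oplus H^0(D^{(3)})$. Let $x\in P_\tau$ be orthogonal
to $P_0$. Then $x$ restricts to zero on curves, so $(x,0)$ is a cocycle. By
hypothesis its class lies in $\gr_2J^3(1)$. By \eqref{gysin} it comes from
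$\gr_0H^1(E)$. The map in \eqref{gysin} is induced by a map of weight
spectral sequences that is given on $E_1$ by algebraic correspondences
between the strata \cite[2.20]{Sa}. The term $E_1^{1,0}$ for $E$ is an
$H^0$. So the class of $(x,0)$ has a representative in
$P_0\oplus H^0(D^{(3)})$, and $x\in\im\rho+P_0$. By Lemma \ref{radical},
$x\in\im\Delta+P_0$.

It remains to see that $\tau^\vee(-1)$ does not occur in $H^3_\lambda(X)$
either. The class $[\gr_2H^3(X)(1)]-[\gr_2H^2(X)(1)]$ is constant, and hence
fixed by complex conjugation. Having weight $0$, it is self-dual. So is
$\gr_2H^2(X)(1)$, by \eqref{duality}. Therefore $[\gr_2H^3(X)(1)]$ is
self-dual.
\end{proof}

\begin{proof}[Proof of Theorem \ref{threefold}]
By Lemma \ref{constant} and \eqref{duality}, it suffices to treat a
representation $\tau(-1)$ of weight $2$ that does not occur in
$H^3_\lambda(X)$. For a realization $\mu$ let $m(\mu)$ be the dimension of
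$e_\tau\coker\rho$. By Lemma \ref{constant}, the multiplicity of $\tau(-1)$
in $H^3_\mu(X)$ is
\[
\bigl(m(\mu)-m(\lambda)\bigr)/\dim\tau .
\]
So it is enough to show $m(\mu)\le m(\lambda)$ above a set of primes of
density one.

Put $B=e_\tau(\NS(S)\otimes\Qb)$ and
$U_0=e_\tau\rho(\NS(M)\otimes\Qb)\subset B$. Work first in the realization
$\lambda$. By Lemmas \ref{radical} and \ref{cokernel}, we can adjoin
$m(\lambda)$ vectors of $B$ to $U_0$ to get a space $U$ with
$P_\tau=\Delta P_\tau+U_\C$. Let $\pi:P_\tau\to B_\C$ be the orthogonal
projection to $P_0$. A vector of $P_\tau$ killed by both $\Delta$ and $\pi$
is orthogonal to $\im\Delta+P_0$. By Lemma \ref{cokernel} it is orthogonal
to $P_{\tau^\vee}$, and so it is zero. By Lemma \ref{perturb} there is a
$\Qb$-linear map $C:B\to U$ such that $\Delta+C\pi$ is invertible on
$P_\tau$.

The maps $e_\tau$ and $C\pi e_\tau$ are algebraic correspondences on $S$ with
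coefficients in $\Qb$. Thus in every realization we can form
\[
\theta=\det\bigl(1-e_\tau+\Delta e_\tau+C\pi e_\tau\mid P\bigr).
\]
This is a polynomial over $\Qb$ in traces of words in
$\Delta=\rho\Lambda\rho^t$ and algebraic correspondences. The words without
$\Delta$ have rational traces independent of $\ell$ \cite{KM}, and the
traces of the others lie in $\NN$ by Lemma \ref{ring}. So
$\theta\in\NN\otimes\Qb$, and $\theta_\lambda\ne0$.

By Corollary \ref{densitycor}, $\theta_\mu\ne0$ for all $\mu$ above a set of
primes of density one. For these $\mu$ we have $P_\tau=\Delta P_\tau+U_\C$.
Since $\im\rho$ contains $\Delta P_\tau$ and $U_0$, it follows that
$m(\mu)\le m(\lambda)$.

If $\tau(-1)$ does not occur in $H^*_\lambda(X)$ at all, then by Lemma
\ref{constant} it has the same multiplicity in $H^2_\mu(X)$ as in
$H^3_\mu(X)$, and occurs in no other degree. This gives the last assertion.
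\end{proof}

Let $b_3$ be the third Betti number of $X$. Let
\[
M(b)=\prod_{q\text{ prime}}q^{\sum_{i\ge0}\lfloor b/(q^i(q-1))\rfloor}
\]
be Minkowski's bound.

\begin{cor}
\label{threecor}
There is a set $\mathcal L$ of primes of density one such that, for
$\lambda$ above $\mathcal L$:
\begin{enumerate}
\item[(i)] the minimal polynomial of each $\sigma\in W$ on $H^3_\lambda(X)$
lies in $\Q[T]$ and is independent of $\lambda$;
\item[(ii)] the kernel of $I$ on $H^3_\lambda(X)$ is independent of
$\lambda$, and its index divides $M(b_3)$. In particular, the action is tame
if $p>b_3+1$.
\end{enumerate}
If $\gr_2H^3(X)$ has no repeated constituent for a set of $\ell$ of positive
upper density, then each $H^k_\lambda(X)$ is the same for all $\lambda$ with
$\ell\ne p$.
\end{cor}

\begin{proof}
The terms $E_1^{a,b}$ have constant semisimplification, so only finitely
many irreducible representations occur as $\lambda$ varies. Let $\Sigma$ be
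the set of those that occur in $H^3_\lambda(X)$ for every $\lambda$. By
Theorem \ref{threefold}, $\Sigma$ is the exact set of constituents above a
set $\mathcal L$ of density one. It is stable under $\mathrm{Aut}(\C)$. So
$\bigoplus_{\tau\in\Sigma}\tau$ has rational traces and dimension at most
$b_3$. This gives (i), and (ii) follows from Schur's theorem
\cite[\S2]{Se}.

Under the last hypothesis, for some $\lambda$ above $\mathcal L$ the class of
$\gr_2H^3(X)$ is the sum of the members of $\Sigma$ of weight $2$, each taken
once. In every realization $\gr_2H^3(X)$ contains these constituents. Its
dimension is constant, by Lemma \ref{constant}, \eqref{duality} and the
constancy of $b_3$. So its class is constant, and Lemma \ref{constant} and
\eqref{duality} finish the proof.
\end{proof}

\section{Varieties with finite Albanese morphism}
\label{alb}

We first work over $\C$. Let $X$ be smooth, projective and connected of
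dimension $d$, with finite Albanese morphism $a:X\to A$. Put $H=H^*(X,\C)$.
Multiplication by $v\in H^1$ makes $H$ a complex $(H,v)$. Let
\[
R^i=\{v\in H^1:H^i(H,v)\ne0\}.
\]
We use the following known results.
\begin{enumerate}
\item[(GV1)] For $v$ near $0$, $H^i(H,v)$ has the same dimension as the
$i$-th cohomology group of the rank one local system $\exp(v)$. This follows
from formality \cite{DGMS} and Theorem B of \cite{DP}.
\item[(GV2)] If $\mathcal P$ is a perverse sheaf on an abelian variety $A$,
the characters $\eta$ of $\pi_1(A)$ with $H^i(A,\mathcal P\otimes\eta)\ne0$
form a finite union of translates of character groups of quotients $A/B$,
with $\dim B\ge|i|$. See \cite[\S7]{Sc}.
\end{enumerate}
The sheaf $a_*\C[d]$ is perverse and $R^i$ is a cone. Hence $R^i$ is a finite
union of subspaces $H^1(A/B,\C)$, and
\begin{equation}
\label{codim}
\operatorname{codim}R^i\ge2|i-d| .
\end{equation}
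For an abelian subvariety $B\subset A$, let $X\to Y_B\to A/B$ be the Stein
factorization, and put $H_B=H^*(Y_B,\C)$.

\begin{lem}
\label{stein}
Suppose $\dim B=b$ and $H^1(A/B,\C)\subset R^{d-b}$. Then $H_B\to H$ is
injective. For general $v\in H^1(A/B,\C)$, the complex $(H_B,v)$ has
cohomology only in degree $d-b$, and $H^{d-b}(H_B,v)\to H^{d-b}(H,v)$ is an
isomorphism.
\end{lem}

\begin{proof}
The fibers of $g:X\to A/B$ have dimension at most $b$. By \cite{BBD},
\[
Rg_*\C[d]=\bigoplus_{|i|\le b}\mathcal P^i[-i],
\]
with $\mathcal P^i$ semisimple perverse and
$\mathcal P^{-i}\cong\mathcal P^i$. By (GV1) and (GV2), for general $v$ we
have
\begin{equation}
\label{euler}
\dim H^{d-b}(H,v)=\chi(A/B,\mathcal P^b).
\end{equation}
So $\mathcal P^b\ne0$. Let $T$ be the support of one of its simple summands,
and let $X_t$ be the fiber over a general point of $T$. Then
$H^{d+b-\dim T}(X_t,\C)\ne0$, so $d+b-\dim T\le2\dim X_t$. On the other hand
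$\dim X_t\le b$ and $\dim X_t\le d-\dim T$. Therefore $\dim X_t=b$,
$\dim T=d-b$ and $T=g(X)$. Generically on $T$, the sheaf $\mathcal P^b$ is
$R^{2b}g_*\C[d-b]$. It is therefore the direct image of the intersection
complex of $Y_B$.

Put $X_B=A\times_{A/B}Y_B$. This is a $B$-torsor over $Y_B$, and so it is
normal and irreducible of dimension $d$. The map $X\to X_B$ is finite and
surjective. The trace makes $\C_{X_B}[d]$ a direct summand of the direct
image of $\C_X[d]$. Hence it is the intersection complex of $X_B$, and
$\C_{Y_B}[d-b]$ is that of $Y_B$. So the right side of \eqref{euler} is
$(-1)^{d-b}\chi(Y_B)$.

The trace also makes $(H^*(X_B,\C),v)$ a direct summand of $(H,v)$. By the
Leray--Hirsch theorem this summand is $(H_B,v)\otimes H^*(B,\C)$. By
\eqref{codim} its cohomology lies in degrees between $d-b$ and $d+b$. Since
$H^*(B,\C)$ occupies the degrees from $0$ to $2b$, the cohomology of
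$(H_B,v)$ lies in degree $d-b$. It has dimension $(-1)^{d-b}\chi(Y_B)$, and
it injects into $H^{d-b}(H,v)$. Now compare with \eqref{euler}.
\end{proof}

\begin{prop}
\label{nocancel}
Suppose $D\ne1$ is a reductive group of automorphisms of the graded algebra
$H$, acting trivially on $H^1$.
\begin{enumerate}
\item[(i)] $D$ acts nontrivially on $H^d$.
\item[(ii)] Suppose $D$ preserves the image of every $H_B$. Then there is a
$B$ such that $H_B\to H$ is injective and some nontrivial irreducible
representation of $D$ has nonzero multiplicity in $\sum(-1)^k[H^k_B]$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $H'\ne0$ be the sum of the nontrivial isotypic components of $H$. It is
a direct summand of each complex $(H,v)$. The $(H',v)$ are the fibers of a
complex of free modules on the affine space $H^1$, which is not exact at the
origin. Let $Z$ be an irreducible component of the locus where it is not
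exact, and let $c$ be the codimension of $Z$.

By Lemma \ref{acyclic} at the generic point of $Z$, we have
$H^i(H',v)\ne0$ for all $v\in Z$ and for $c+1$ consecutive values of $i$. By
\eqref{codim}, each of these satisfies $2|i-d|\le c$. So $c=2b$ is even, and
the values are $d-b,\dots,d+b$. This proves (i).

Moreover, by \eqref{codim} again, $Z$ is a component of $R^{d-b}$. So
$Z=H^1(A/B,\C)$ with $\dim B=b$. By Lemma \ref{stein}, for general $v\in Z$
we have
\[
\sum(-1)^k[H^k_B]=(-1)^{d-b}[H^{d-b}(H,v)]
\]
as virtual representations of $D$. The space on the right contains
$H^{d-b}(H',v)\ne0$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{albanese}]
Let $\lambda$ and $\mu$ be two realizations. Let $\mathcal G$ be the Zariski
closure of the image of $W$ in
$\GL(H^*_\lambda(X))\times\GL(H^*_\mu(X))$, and let $D$ be the kernel of its
first projection. Both groups are reductive. By symmetry it suffices to show
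that $D=1$.

Let $K'$ be the field of definition of the endomorphisms of the Albanese
variety $A$. Its Weil group is the kernel of the action of $W$ on
$\End(\bar A)\otimes\C\subset\End(H^1_\lambda(X))$. This action has finite
image, and $D$ acts trivially there. So $D$ lies in the closure of the Weil
group of $K'$, and we may replace $K$ by $K'$. Then every abelian subvariety
$B$ is defined over $K$. So is $X\to Y_B$, since $X$ maps to its Albanese
torsor over $K$.

Two fiber functors over $\C$ on the Tannakian category generated by
$H^*_\et(\bar X,\Q_\ell)$ are isomorphic. We can therefore identify the
algebra $H^*_\mu(X)$ with $H$ in such a way that the image of
$H^*_\mu(Y_B)$ is the image of $H_B$, for every $B$. The group $D$ acts
faithfully on this algebra and preserves these images. It acts trivially on
$H^1$, by Theorem \ref{known}(ii).

Suppose $D\ne1$, and take $B$ as in Proposition \ref{nocancel}(ii). Then
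$H^*_\lambda(Y_B)\subset H^*_\lambda(X)$ and
$H^*_\mu(Y_B)\subset H^*_\mu(X)$ are representations of $\mathcal G$, and
$D$ acts trivially on the first. By Theorem \ref{known}(i),
$\chi_\lambda(Y_B)=\chi_\mu(Y_B)$ as virtual representations of
$\mathcal G$. This contradicts the choice of $B$.
\end{proof}

\section{Semistability and finite coefficients}
\label{modn}

\begin{lem}
\label{minkowski}
Suppose $n$ is prime to $p$, $r\ge1$, and $n\notin N(r)$.
\begin{enumerate}
\item[(i)] Suppose $\sigma\in I$ and $(\sigma-1)^r$ kills
$H^k_\et(\bar X,\Z/n\Z)$. If $\lambda$ lies above a prime $\ell$ dividing
$n$, then the order of $\sigma$ on $H^k_\lambda(X)$ is a power of $\ell$. It
is $1$ if $n$ is a power of $\ell$.
\item[(ii)] Suppose $m$ is prime to $p$ and to the order of the torsion of
$H^*(X(\C),\Z)$. If $H^k_\et(\bar X,\Q_\ell)$ is semistable for all $\ell$
dividing $m$, then $(\sigma-1)^{k+1}$ kills $H^k_\et(\bar X,\Z/m\Z)$ for all
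$\sigma\in I$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $T$ be $H^k_\et(\bar X,\Z_\ell)$ modulo torsion. If $\ell^e$ divides $n$
exactly, then $T/\ell^eT$ is a subquotient of $H^k_\et(\bar X,\Z/n\Z)$. So in
(i) we have $(\sigma-1)^r\in\ell^e\End(T)$. The eigenvalues of $\sigma$ are
roots of unity congruent to $1$, and hence have $\ell$-power order. If
$n=\ell^e$ then $r<e(\ell-1)$, and they are $1$ by Theorem 3.2 of \cite{SZ}.

The weights of $H^k$ lie between $0$ and $2k$, and the monodromy operator
lowers them by $2$. So in (ii) we have $(\sigma-1)^{k+1}T=0$. Since there is
no $\ell$-torsion, $H^k_\et(\bar X,\Z/\ell^e\Z)=T/\ell^eT$ for all $e$.
\end{proof}

The next two results are analogues of Theorem 5.10 of \cite{SZ}.

\begin{thm}
Suppose $X$ has dimension $d\ge1$ and finite Albanese morphism. Then these
conditions are equivalent:
\begin{enumerate}
\item[(a)] for some prime $\ell$, possibly $p$, both
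$H^1_\et(\bar X,\Q_\ell)$ and $H^d_\et(\bar X,\Q_\ell)$ are semistable;
\item[(b)] for every prime $\ell$, including $p$, and every $k$,
$H^k_\et(\bar X,\Q_\ell)$ is semistable;
\item[(c)] for every $n$ prime to $p$ and to the order of the torsion of
$H^*(X(\C),\Z)$, every $k$, and every $\sigma\in I$, $(\sigma-1)^{k+1}$ kills
$H^k_\et(\bar X,\Z/n\Z)$;
\item[(d)] for some $n\notin N(d+1)$ prime to $p$, and every $\sigma\in I$,
$(\sigma-1)^{d+1}$ kills $H^1_\et(\bar X,\Z/n\Z)$ and
$H^d_\et(\bar X,\Z/n\Z)$.
\end{enumerate}
\end{thm}

\begin{proof}
By Proposition \ref{nocancel}(i), the order of $\sigma\in I$ on
$H^*_\lambda(X)$ equals its order on $H^1_\lambda(X)\oplus H^d_\lambda(X)$.
By Theorem \ref{albanese} this order is independent of $\lambda$. So (a) and
(b) are equivalent. Under (d) the order is $1$ by Lemma \ref{minkowski}(i),
whether $n$ has one prime factor or several. Lemma \ref{minkowski}(ii) shows
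that (b) implies (c), and (c) implies (d) on taking $n$ to be a large prime.
\end{proof}

\begin{thm}
Suppose $\dim X=3$. Then these conditions are equivalent:
\begin{enumerate}
\item[(a)] $H^3_\et(\bar X,\Q_\ell)$ is semistable for some $\ell\ne p$;
\item[(b)] $H^3_\et(\bar X,\Q_\ell)$ is semistable for a set of primes
$\ell$ of density one;
\item[(c)] for some $n$ prime to $p$ and not in $\{1,2,3,4,5,8,9,16\}$, and
every $\sigma\in I$, $(\sigma-1)^4$ kills $H^3_\et(\bar X,\Z/n\Z)$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\Sigma$ be as in the proof of Corollary \ref{threecor}. Condition (b)
says that $I$ acts trivially on every member of $\Sigma$. These occur in
every realization with $\ell\ne p$, so (a) and (b) are equivalent. The
excluded set in (c) is $N(4)$, so (c) implies (b) by Lemma
\ref{minkowski}(i). For the converse, apply Lemma \ref{minkowski}(ii) to a
large prime in the set of density one.
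\end{proof}

\begin{rem}
The exceptional primes for threefolds enter only through Corollary
\ref{densitycor}. If the operator $\Lambda$ of the variety $M$ in
\S\ref{three} is given by one algebraic cycle for all $\ell$, then the
determinant $\theta$ is an algebraic number. In that case our results on
threefolds hold for every $\ell\ne p$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{ALT} K.~Adiprasito, G.~Liu, M.~Temkin,
\emph{Semistable reduction in characteristic $0$}, arXiv:1810.03131.

\bibitem{AK} A.~Altman, S.~Kleiman,
\emph{Bertini theorems for hypersurface sections containing a subscheme},
Comm. Algebra \textbf{7} (1979).

\bibitem{BBD} A.~Beilinson, J.~Bernstein, P.~Deligne,
\emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem{CL} B.~Chiarellotto, C.~Lazda, \emph{Around $\ell$-independence},
Compos. Math. \textbf{154} (2018).

\bibitem{Cl} L.~Clozel, \emph{\'Equivalence num\'erique et \'equivalence
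cohomologique pour les vari\'et\'es ab\'eliennes sur les corps finis},
Ann. of Math. \textbf{150} (1999).

\bibitem{CI} R.~Coleman, A.~Iovita, \emph{The Frobenius and monodromy
operators for curves and abelian varieties}, Duke Math. J. \textbf{97}
(1999).

\bibitem{dJ} A.~J.~de Jong, \emph{Families of curves and alterations},
Ann. Inst. Fourier \textbf{47} (1997).

\bibitem{W1} P.~Deligne, \emph{La conjecture de Weil I},
Publ. Math. IHES \textbf{43} (1974).

\bibitem{H3} P.~Deligne, \emph{Th\'eorie de Hodge III},
Publ. Math. IHES \textbf{44} (1974).

\bibitem{W2} P.~Deligne, \emph{La conjecture de Weil II},
Publ. Math. IHES \textbf{52} (1980).

\bibitem{DGMS} P.~Deligne, P.~Griffiths, J.~Morgan, D.~Sullivan,
\emph{Real homotopy theory of K\"ahler manifolds},
Invent. Math. \textbf{29} (1975).

\bibitem{DP} A.~Dimca, S.~Papadima, \emph{Non-abelian cohomology jump loci
from an analytic viewpoint}, Commun. Contemp. Math. \textbf{16} (2014).

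\bibitem{EJ} A.-S.~Elsenhans, J.~Jahnel, \emph{On the characteristic
polynomial of the Frobenius on \'etale cohomology},
Duke Math. J. \textbf{164} (2015).

\bibitem{Fo} J.-M.~Fontaine, \emph{Repr\'esentations $\ell$-adiques
potentiellement semi-stables}, Ast\'erisque \textbf{223} (1994).

\bibitem{GL} M.~Green, R.~Lazarsfeld, \emph{Higher obstructions to deforming
cohomology groups of line bundles}, J. Amer. Math. Soc. \textbf{4} (1991).

\bibitem{SGA7} A.~Grothendieck, P.~Deligne, N.~Katz,
\emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique (SGA 7)},
Lecture Notes in Math. \textbf{288}, \textbf{340}.

\bibitem{KM} N.~Katz, W.~Messing, \emph{Some consequences of the Riemann
hypothesis for varieties over finite fields},
Invent. Math. \textbf{23} (1974).

\bibitem{KKMS} G.~Kempf, F.~Knudsen, D.~Mumford, B.~Saint-Donat,
\emph{Toroidal embeddings I}, Lecture Notes in Math. \textbf{339}.

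\bibitem{Kl} S.~Kleiman, \emph{Geometry on Grassmannians and applications to
splitting bundles and smoothing cycles}, Publ. Math. IHES \textbf{36} (1969).

\bibitem{LP} R.~Lazarsfeld, M.~Popa, \emph{Derivative complex, BGG
correspondence, and numerical inequalities for compact K\"ahler manifolds},
Invent. Math. \textbf{182} (2010).

\bibitem{No} R.~Noot, \emph{The system of representations of the
Weil--Deligne group associated to an abelian variety},
Algebra Number Theory \textbf{7} (2013).

\bibitem{Oc} T.~Ochiai, \emph{$\ell$-independence of the trace of monodromy},
Math. Ann. \textbf{315} (1999).

\bibitem{PS} C.~Peskine, L.~Szpiro, \emph{Dimension projective finie et
cohomologie locale}, Publ. Math. IHES \textbf{42} (1973).

\bibitem{RZ} M.~Rapoport, T.~Zink, \emph{\"Uber die lokale Zetafunktion von
Shimuravariet\"aten. Monodromiefiltration und verschwindende Zyklen in
ungleicher Charakteristik}, Invent. Math. \textbf{68} (1982).

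\bibitem{Sa} T.~Saito, \emph{Weight spectral sequences and independence of
$\ell$}, J. Inst. Math. Jussieu \textbf{2} (2003).

\bibitem{Sc} C.~Schnell, \emph{Holonomic $\mathcal D$-modules on abelian
varieties}, Publ. Math. IHES \textbf{121} (2015).

\bibitem{Se} J.-P.~Serre, \emph{Bounds for the orders of the finite subgroups
of $G(k)$}, in: Group representation theory, EPFL Press, 2007.

\bibitem{ST} J.-P.~Serre, J.~Tate, \emph{Good reduction of abelian
varieties}, Ann. of Math. \textbf{88} (1968).

\bibitem{SZ} A.~Silverberg, Yu.~G.~Zarhin, \emph{\'Etale cohomology and
reduction of abelian varieties}, arXiv:math/9808125.

\bibitem{Um} N.~Umezaki, \emph{On uniform bound of the maximal subgroup of
the inertia group acting unipotently on $\ell$-adic cohomology},
preprint, 2012.

\bibitem{Za} H.~Zassenhaus, \emph{On the spinor norm},
Arch. Math. \textbf{13} (1962).

\end{thebibliography}

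\end{document}
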